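\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}

\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\one{\mathbf{1}}
\DeclareMathOperator{\rk}{rk}

\title{On the number of perfect codes and perfect colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there are at most $2^{2^{(n+1)/2}}$ binary $1$-perfect codes of length~$n$. Together with Vasil'ev's construction of 1962, this shows that the double logarithm of their number is $n/2+O(\log n)$; earlier bounds placed it only between about $n/2$ and about~$n$. We prove a similar upper bound for every alphabet.

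By a different method, based on the geometry of numbers, we show that the Hamming graph $H(n,q)$ has at most $\exp(q^{\,n-\Omega(\sqrt n)})$ perfect colorings with a bounded number of colors. The same method shows that there are at most $2^{2^{n-\Omega(\sqrt n)}}$ bent functions in $n$ variables.
\end{abstract}

\section{Introduction}

We determine, on the doubly logarithmic scale, how many binary $1$-perfect codes there are. Doubly exponential families of such codes have been known since the work of Vasil'ev~\cite{Vasilev}, but the known upper bounds had twice as large a second exponent. We show that Vasil'ev's exponent is the true one. We then treat perfect codes as a special case of perfect colorings of Hamming graphs and bound the number of those as well.
\medskip

The vertices of the \emph{Hamming graph} $H(n,q)$ are the words of length~$n$ over an alphabet $\Sigma$ with $q$ symbols; its edges join words at Hamming distance~$1$. A map from the vertices onto $\{1,\dots,k\}$ is a \emph{perfect $k$-coloring} if the number $S_{i,j}$ of neighbors of color~$j$ of a vertex of color~$i$ depends only on $i$ and~$j$. The matrix $S=(S_{i,j})$ is the \emph{quotient matrix}. A set of words is a \emph{$1$-perfect code} if every ball of radius~$1$ contains exactly one of its elements. Such a code and its complement form a perfect $2$-coloring. We write $P_q(n)$ for the number of $1$-perfect codes in $H(n,q)$ and put $P(n)=P_2(n)$. Binary $1$-perfect codes exist exactly when $n+1$ is a power of~$2$.

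Krotov~\cite{Krotov} considers two questions about a given quotient matrix: the least dimension in which it occurs, and the greatest dimension in which it occurs with all arguments essential. His colorings are assembled from partitions into $1$-perfect and related codes. We study a third question.

\begin{itemize}
\item[{[$\#$]}] How many perfect colorings does $H(n,q)$ have? In particular, how fast does $P(n)$ grow?
\end{itemize}

The second part of this question is a long-standing problem on perfect codes; see \cite{Heden,KroAvg}. The following bounds are due to Vasil'ev~\cite{Vasilev} and Avgustinovich~\cite{Avg}, respectively.

\begin{proposition}\label{p:known}
If $n\ge3$ and $n+1$ is a power of~$2$, then
\[
\frac{2^{(n+1)/2}}{n+1}\le\log_2P(n)\le 2^{\,n-\frac32\log_2n+O(\log\log n)}.
\]
\end{proposition}

Later improvements of the lower bound, up to~\cite{KroAvg}, change only lower-order terms of $\log_2P(n)$. The upper bound rests on the fact that a perfect code is determined by its words of middle weight. We know of no earlier bound that saves more than a polynomial factor in~$2^n$.

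Our results are as follows.
Theorem~\ref{th:main} states that
\[
\log_2P(n)\le 2^{(n+1)/2},
\]
so that $\log_2\log_2P(n)=n/2+O(\log n)$. A factor of $n+1$ between the two bounds on $\log_2P(n)$ remains, and we do not remove it.
Corollaries~\ref{c:part} and~\ref{c:def} give the corresponding results for partitions into perfect codes and for the number of codewords needed to identify a code.
Theorem~\ref{th:q} bounds $\log_qP_q(n)$ by $(n+1)q^{(n+1)/2}$ for every~$q$.
Theorem~\ref{th:col} bounds the number of all perfect colorings with not too many colors by $\exp(q^{\,n-\gamma\sqrt n})$, where $\gamma=\gamma(q)>0$.
Theorem~\ref{th:bent} bounds the logarithm of the number of bent functions by $O(n^22^{\,n-\sqrt{n/(2\pi)}})$; the best earlier bound known to us is $(\frac{11}{32}+o(1))2^n$~\cite{PotBent}.
We do not claim that Theorem~\ref{th:q} for $q>2$, or Theorems~\ref{th:col} and~\ref{th:bent}, are tight.

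The proofs in Section~\ref{s:main} reveal a code in a random lexicographic order. Counting by revealing an object in a random order goes back to Radhakrishnan's proof of Br\`egman's theorem~\cite{Radh}, and random lexicographic orders were used by Linial and Luria~\cite{LL} to count high-dimensional permutations. The scanning procedure in Theorem~\ref{th:q} is that of lexicographic codes~\cite{CS}, with a list of exceptions added. Section~\ref{s:lat} uses the reverse Minkowski theorem of Regev and Stephens-Davidowitz~\cite{RS}. The next subsection collects the background for Section~\ref{s:lat}; Section~\ref{s:main} does not depend on it.

\subsection{Eigenspaces and lattices}\label{s:prelim}

The adjacency matrix $A$ of $H(n,q)$ has the eigenvalues $\lambda_d=n(q-1)-qd$, $0\le d\le n$. The eigenspace $U(n,d)$ of $\lambda_d$ has dimension $D(n,d)=\binom nd(q-1)^d$; for other values of~$d$ we put $U(n,d)=0$. Separating one coordinate gives the orthogonal decomposition
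\begin{equation}\label{eq:split}
U(n,d)=\bigl(\one\otimes U(n-1,d)\bigr)\oplus\bigl(\one^\perp\otimes U(n-1,d-1)\bigr),
\end{equation}
where $\one\in\R^\Sigma$ is the all-one vector. The automorphism group of $H(n,q)$ acts irreducibly on $U(n,d)$. Indeed, the graph is distance-transitive, so the projector onto an invariant subspace is a polynomial in~$A$, and hence is scalar on $U(n,d)$.

\begin{lemma}[see, e.g., \cite{KroPot}]\label{l:eig}
If a perfect coloring of $H(n,q)$ has quotient matrix~$S$, then the characteristic function of each color lies in the sum of those $U(n,d)$ for which $\lambda_d$ is an eigenvalue of~$S$.
\end{lemma}

A \emph{lattice} is a discrete subgroup $L$ of a Euclidean space. We write $\rk L$ for its rank and $\det L$ for its covolume in its linear span. Functions on a finite set have the norm $|f|^2=\sum_xf(x)^2$. If a subspace $W$ is spanned by vectors of~$L$, then $\det L$ is the product of the determinants of $L\cap W$ and of the projection of $L$ onto~$W^\perp$.

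\begin{proposition}[{\cite[Theorem~1.2]{RS}}]\label{p:RM}
Let $L$ be a lattice of rank $r$ all of whose sublattices have determinant at least~$1$, and let $\tau=10(\ln r+2)$. Then $\sum_{f\in L}e^{-\pi\tau^2|f|^2}\le 3/2$.
\end{proposition}

For a lattice with many symmetries, only one determinant has to be checked. This is a well-known consequence of the theory of Stuhler~\cite{Stuhler} and Grayson~\cite{Grayson}; we include the argument.

\begin{lemma}\label{l:count}
Let $L$ be a lattice of rank $r\ge1$ whose group of isometries acts irreducibly on its span. Put $\sigma=(\det L)^{1/r}$ and $\tau=10(\ln r+2)$. Then at most $\frac32\exp(\pi\tau^2R/\sigma^2)$ vectors $f\in L$ satisfy $|f|^2\le R$.
\end{lemma}

\begin{proof}
Let $s$ be the minimum of $(\det L')^{1/\rk L'}$ over the nonzero sublattices $L'\subseteq L$; it is attained by discreteness. The function $F(L')=\ln\det L'-\rk L'\cdot\ln s$ is nonnegative. The standard inequality
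\[
\det(L_1+L_2)\det(L_1\cap L_2)\le\det L_1\det L_2
\]
shows that $F(L_1)=F(L_2)=0$ implies $F(L_1+L_2)=0$. Take $L'$ of maximal rank with $F(L')=0$. For every isometry $g$ of~$L$, the lattice $L'+gL'$ has the same rank as~$L'$. Thus the span of $L'$ is invariant, and $L'$ has rank~$r$. It follows that $s^r=\det L'\ge\det L$, that is, $s\ge\sigma$.

Hence Proposition~\ref{p:RM} applies to $\sigma^{-1}L$. Each $f$ with $|f|^2\le R$ contributes at least $e^{-\pi\tau^2R/\sigma^2}$ to the sum there.
\end{proof}

\section{Main bound}\label{s:main}

In the binary case we work with extended codes. Put $m=n+1$, and call a word of $\{0,1\}^m$ \emph{even} or \emph{odd} according to its weight. An \emph{extended perfect code} is a set $C$ of even words such that every odd word has exactly one neighbor in~$C$. Appending a parity bit is a bijection from the $1$-perfect codes of length~$n$ to the extended perfect codes of length~$m$. Addition of words is modulo~$2$, and $e_i$ is the word whose only $1$ is in position~$i$.

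We need two ingredients: a bound on the number of codes in terms of the choices made when they are reconstructed, and an estimate showing that choices are rare.

\subsection{Reconstruction in a given order}

Fix a linear order $\prec$ on $\{0,1\}^m$. We build a set $C^*$ of even words, starting from the empty set. At any moment, an odd word is \emph{covered} if it has a neighbor in~$C^*$, and an even word is \emph{free} if none of its neighbors is covered. Go through the odd words in the order~$\prec$. If the current word $y$ is covered, skip it. Otherwise, add one of its free neighbors to~$C^*$; if it has none, stop.

Every extended perfect code $C$ arises from exactly one sequence of choices, namely by always adding the neighbor of $y$ that lies in~$C$. This neighbor is free: it is not yet in~$C^*$, and its neighborhood is disjoint from those of the other codewords. For this sequence of choices, let $N_y\ge1$ be the number of free neighbors of $y$ when $y$ is reached, and put
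\[
w(C,\prec)=\sum_y(N_y-1),
\]
where the sum is over the words $y$ that are not skipped.

\begin{lemma}\label{l:kraft}
For every order $\prec$, we have $\sum_C2^{-w(C,\prec)}\le1$, where $C$ runs over the extended perfect codes of length~$m$.
\end{lemma}

\begin{proof}
Make each choice uniformly at random among the free neighbors. The result is $C$ with probability $\prod_yN_y^{-1}$. This is at least $2^{-w(C,\prec)}$, because $N\le2^{N-1}$ for every positive integer~$N$. The events corresponding to different codes are disjoint.
\end{proof}

\subsection{Lexicographic orders}

Let $<$ be the lexicographic order on $\{0,1\}^m$, with position~$1$ the most significant. Denote by $\mu(z)$ the smallest neighbor of~$z$. For $z\ne0$, it is obtained by replacing the leftmost $1$ of $z$ with~$0$.

\begin{lemma}\label{l:match}
Let $M$ be a partition of $\{1,\dots,m\}$ into pairs. At most $2^{m/2+1}$ words $z$ satisfy
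\begin{equation}\label{eq:first}
\mu(z)\le\mu(z+e_i+e_j)\qquad\text{for all }\{i,j\}\in M.
\end{equation}
\end{lemma}

\begin{proof}
Call the smaller element of each pair a \emph{leading} position. Let $Z$ be the set of the $2^{m/2}$ words that vanish in all leading positions. It suffices to map the solutions of~\eqref{eq:first} outside $Z$ injectively into~$Z$.

Let $z$ be such a solution. Take $\{i,j\}\in M$ with $i<j$ and $z_i=1$, and put $z'=z+e_i+e_j$. Then $z'<z$. If the leftmost $1$ of $z$ were in a position $a<i$, we would have
\[
\mu(z')=z'+e_a<z+e_a=\mu(z),
\]
contrary to~\eqref{eq:first}. So the leftmost $1$ of $z$ is in position~$i$. In particular, $i$ is the only leading position in which $z$ has a~$1$, and $z'\in Z$.

Now $\mu(z)=z+e_i=z'+e_j$ is a neighbor of~$z'$. By~\eqref{eq:first}, it is the smallest one. Thus $j$ is the position in which $z'$ differs from $\mu(z')$. Hence $z'$ determines~$j$, the pair $\{i,j\}$, and~$z$.
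\end{proof}

For $v\in\{0,1\}^m$, let $\prec_v$ be the translated order: $x\prec_vx'$ if $x+v<x'+v$.

\begin{lemma}\label{l:rare}
If $C$ is an extended perfect code of length $m$ and $v$ is a uniformly random word, then $\E\,w(C,\prec_v)\le2^{m/2}$.
\end{lemma}

\begin{proof}
The number $w(C,\prec_v)$ counts the pairs $(y,x)$ such that $y$ is not skipped and $x\notin C$ is a free neighbor of $y$ when $y$ is reached.

Fix an even word $x\notin C$. Each neighbor $x+e_i$ is adjacent to exactly one codeword, which has the form $x+e_i+e_j$ with $j\ne i$. This codeword is also the one adjacent to $x+e_j$. Therefore
\[
M_x=\bigl\{\{i,j\}:\ x+e_i+e_j\in C,\ i\ne j\bigr\}
\]
is a partition of the positions into pairs. It does not depend on~$v$.

Suppose that $(y,x)$ is counted. When $y$ is reached, all earlier odd words are covered. Since $x$ is free, $y$ is the first neighbor of $x$ in the order~$\prec_v$. In particular, $x$ occurs in at most one counted pair.

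Next, let $\{i,j\}\in M_x$ and $c=x+e_i+e_j$. If some neighbor of $c$ preceded~$y$, it would already be covered. The only codeword that can cover it is~$c$, so $c$ would be in~$C^*$. Then $x+e_i$ would be covered and $x$ would not be free. Thus no neighbor of $c$ precedes~$y$.

These two facts say that $z=x+v$ satisfies~\eqref{eq:first} with $M=M_x$. The word $z$ is uniformly distributed, so by Lemma~\ref{l:match} this has probability at most $2^{1-m/2}$. There are fewer than $2^{m-1}$ choices of~$x$, and the lemma follows.
\end{proof}

\subsection{The number of codes}

\begin{theorem}\label{th:main}
If $n\ge3$ and $n+1$ is a power of $2$, then
\[
\frac{2^{(n+1)/2}}{n+1}\le\log_2P(n)\le2^{(n+1)/2}.
\]
In particular, $\log_2\log_2P(n)=n/2+O(\log n)$.
\end{theorem}

\begin{proof}
Average Lemma~\ref{l:kraft} over the orders~$\prec_v$. By Jensen's inequality and Lemma~\ref{l:rare},
\[
1\ge\sum_C\E\,2^{-w(C,\prec_v)}\ge\sum_C2^{-\E\,w(C,\prec_v)}\ge P(n)\,2^{-2^{m/2}},
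\]
which is the upper bound.

The lower bound is Vasil'ev's~\cite{Vasilev}; we recall his codes for use below. Let $C'$ be a $1$-perfect code of length $(n-1)/2$. For every function $\varphi:C'\to\{0,1\}$, the set
\begin{equation}\label{eq:vas}
\Bigl\{\Bigl(u,\ u+c,\ \varphi(c)+\sum_iu_i\Bigr):\ u\in\{0,1\}^{(n-1)/2},\ c\in C'\Bigr\}
\end{equation}
is a $1$-perfect code of length~$n$. Different functions give different codes, and $|C'|=2^{(n+1)/2}/(n+1)$.
\end{proof}

A perfect $(n+1)$-coloring of $H(n,2)$ in which every vertex has one neighbor of each other color is an ordered partition into $1$-perfect codes.

\begin{corollary}\label{c:part}
If $n+1$ is a power of~$2$, then the number of such colorings is $2^{2^{n/2+O(\log n)}}$.
\end{corollary}

\begin{proof}
Every $1$-perfect code $C$ gives the partition $C$, $C+e_1$, \dots, $C+e_n$. Hence the number lies between $P(n)$ and $P(n)^{n+1}$.
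\end{proof}

A \emph{defining set} of a $1$-perfect code is a subset that lies in no other $1$-perfect code of the same length. Avgustinovich's argument uses $2^n/n^{O(1)}$ codewords to identify a code. About the square root of this number is enough.

\begin{corollary}\label{c:def}
Every binary $1$-perfect code of length $n\ge3$ has a defining set of at most $2^{(n+1)/2}$ words. Every defining set of a code~\eqref{eq:vas} has at least $2^{(n+1)/2}/(n+1)$ words.
\end{corollary}

\begin{proof}
Pass to the extended code $C$, and choose $v$ with $w(C,\prec_v)\le2^{m/2}$. Let $B$ consist of the codewords added at the steps with $N_y\ge2$. Then $|B|\le2^{m/2}$. Suppose that an extended perfect code $\widetilde C$ contains~$B$, and that the reconstructions of $C$ and $\widetilde C$ agree before $y$ is reached. If $N_y=1$, both add the only free neighbor of~$y$. If $N_y\ge2$, both add the neighbor of $y$ that lies in~$B$. By induction, $\widetilde C=C$.

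A defining set of~\eqref{eq:vas} must contain a word corresponding to each $c\in C'$, since otherwise $\varphi(c)$ could be changed.
\end{proof}

The idea extends to every alphabet, whether or not its size is a prime power. We use a simpler version of the argument, which loses a factor of order $n$ in the logarithm.

\begin{theorem}\label{th:q}
For all integers $q\ge2$ and $n\ge3$,
\[
P_q(n)\le q^{(n+1)q^{(n+1)/2}}.
\]
\end{theorem}

\begin{proof}
For each position, choose a linear order on $\Sigma$ uniformly and independently, and order the words lexicographically. Given a $1$-perfect code~$C$, call a word $x\notin C$ \emph{exceptional} if it precedes all codewords within distance~$2$ of it.

The order and the set of exceptional words determine~$C$. Indeed, the minimum distance of $C$ is at least~$3$. So a word belongs to $C$ if and only if it is not exceptional and no earlier codeword is within distance~$2$ of it.

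Fix $x\notin C$. Its unique neighbor $c^0\in C$ differs from it in some position~$a$. Consider a neighbor $y$ of $x$ that differs from it in a position $i\ne a$. Then $y\notin C$, and the codeword $c$ adjacent to $y$ is not~$c^0$. Hence $c$ differs from $x$ in position~$i$, where $c_i=y_i$, and in one more position~$j$. We have $j\ne a$, because otherwise $c$ and $c^0$ would be at distance at most~$2$. There are $(n-1)(q-1)$ words~$y$, and each codeword obtained in this way arises from exactly two of them. So we get $(n-1)(q-1)/2$ codewords at distance~$2$ from~$x$.

Let $k_i$ be the number of these codewords whose leftmost difference from $x$ is in position~$i$. They have distinct symbols in position~$i$, since each $y$ is adjacent to only one codeword. Thus $0\le k_i\le q-1$, and $x$ precedes all $k_i$ of them with probability
\[
\frac1{k_i+1}\le q^{-k_i/(q-1)};
\]
the inequality follows from the concavity of the logarithm. Also, $x$ precedes $c^0$ with probability $1/2$. These events concern different positions and are independent. Since $\sum_ik_i=(n-1)(q-1)/2$, the word $x$ is exceptional with probability at most $\frac12q^{-(n-1)/2}$.

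Consequently, for every code there is an order with at most $s=\frac12q^{(n+1)/2}$ exceptional words. There are $(q!)^n\le q^{qn}$ orders, and there are at most $(q^n+1)^s\le q^{(n+1)s}$ sets of at most $s$ words. As $s\ge q$, we obtain $P_q(n)\le q^{2(n+1)s}$.
\end{proof}

For prime powers $q>2$, the known lower bounds on $P_q(n)$ are also doubly exponential, but with a smaller second exponent; see~\cite{HedKro}.

\begin{remark}\label{r:multi}
An exponential saving persists for \emph{$t$-fold} perfect binary codes, in which every ball of radius~$1$ contains exactly $t$ codewords, if $t$ is fixed. Use the random order of Theorem~\ref{th:q}, and call $x\notin C$ exceptional if no ball of radius~$1$ containing $x$ has all its codewords before~$x$. Again, the order and the exceptional words determine~$C$.

Put $\Gamma_i=\{i\}\cup\{j:x+e_i+e_j\in C\}$. Each $\Gamma_i$ has at most $t+1$ elements, and each position lies in at most $t+1$ of these sets. So at least $n/(t+1)^2$ of them are pairwise disjoint. If $x$ has the larger symbol in every position of some $\Gamma_i$, then all codewords in the ball around $x+e_i$ precede~$x$. Hence $x$ is exceptional with probability at most $(1-2^{-t-1})^{n/(t+1)^2}$. For large $n$, there are therefore at most $2^{2^{(1-\varepsilon)n}}$ such codes, where $\varepsilon=\varepsilon(t)>0$.
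\end{remark}

\section{Arbitrary quotient matrices and bent functions}\label{s:lat}

The saving in Remark~\ref{r:multi} disappears when $t$ is large. For general perfect colorings, we use instead the fact that their spectral components are, after scaling, short integer vectors. The dimension of an eigenspace can be of order $q^n/\sqrt n$, so linear algebra alone saves only a polynomial factor. However, the integer vectors in an eigenspace turn out to form a sparse lattice.

Let $L(n,d)$ be the lattice of integer-valued functions in $U(n,d)$. It has rank $D(n,d)$, since $\lambda_d$ is an integer. Put
\[
\Delta(n,d)=2\log_q\det L(n,d),\qquad \delta(n,d)=\frac{\Delta(n,d)}{D(n,d)},
\]
with $\Delta(n,d)=D(n,d)=0$ when $d<0$ or $d>n$.

\begin{lemma}\label{l:det}
For every $q\ge2$ there is $\gamma_0>0$ such that $\delta(n,d)\ge\gamma_0\sqrt n$ for all sufficiently large $n$ and all $0\le d\le n$. For $q=2$, we have $\delta(n,d)\ge\sqrt{\pi n/2}-1$.
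\end{lemma}

\begin{proof}
We first show that
\begin{multline}\label{eq:rec}
\Delta(n,d)\ge\Delta(n-1,d)+(q-1)\Delta(n-1,d-1)\\
+\bigl|D(n-1,d)-D(n-1,d-1)\bigr|.
\end{multline}
Abbreviate $L_0=L(n-1,d)$ and $L_1=L(n-1,d-1)$. Let $K=\Z^\Sigma\cap\one^\perp$, and let $K^*$ be the projection of $\Z^\Sigma$ onto $\one^\perp$. These lattices have rank $q-1$ and determinants $q^{1/2}$ and $q^{-1/2}$. For $f\in L(n,d)$ and $a\in\Sigma$, let $f_a$ be obtained by setting the first argument to~$a$. By~\eqref{eq:split}, we have $\sum_af_a\in L_0$ and $f_a-f_b\in L_1$ for all $a,b$.

The intersection of $L(n,d)$ with the first summand of~\eqref{eq:split} is $\one\otimes L_0$. Its projection onto the second summand is a full-rank sublattice of $K^*\otimes L_1$, because the differences $f_a-f_b$ lie in~$L_1$. Recall that $\det(K'\otimes L')=(\det K')^{\rk L'}(\det L')^{\rk K'}$. We obtain
\begin{multline*}
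\Delta(n,d)\ge\bigl(\Delta(n-1,d)+D(n-1,d)\bigr)\\
+\bigl((q-1)\Delta(n-1,d-1)-D(n-1,d-1)\bigr).
\end{multline*}
In the other order, the intersection of $L(n,d)$ with the second summand is $K\otimes L_1$, and its projection onto the first summand is a full-rank sublattice of $\frac1q\one\otimes L_0$. This gives the same inequality with the signs of both terms $D(\cdot,\cdot)$ reversed. Together the two inequalities prove~\eqref{eq:rec}.

Put $\theta=(q-1)/q$. Dividing~\eqref{eq:rec} by $D(n,d)$ gives
\[
\delta(n,d)\ge\frac{n-d}n\,\delta(n-1,d)+\frac dn\,\delta(n-1,d-1)+\Bigl|1-\frac d{\theta n}\Bigr|,
\]
where a term with coefficient zero is omitted, and $\delta(0,0)=0$. Let $T$ be a uniformly random $d$-subset of $\{1,\dots,n\}$, and put $d_l=|T\cap\{1,\dots,l\}|$. Iterating the last inequality yields
\begin{equation}\label{eq:walk}
\delta(n,d)\ge\sum_{l=1}^n\E\,\Bigl|1-\frac{d_l}{\theta l}\Bigr|.
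\end{equation}

Suppose that $|d-\theta n|\ge\sqrt n$. Since $\E d_l=dl/n$, each term of~\eqref{eq:walk} is at least $|1-d/(\theta n)|\ge n^{-1/2}$, and the sum is at least $\sqrt n$.

Suppose now that $|d-\theta n|<\sqrt n$, and let $n/3\le l\le2n/3$. With $\beta(l,j)=\binom lj\theta^j(1-\theta)^{l-j}$, we have
\[
\Pr[d_l=j]=\frac{\beta(l,j)\,\beta(n-l,d-j)}{\beta(n,d)}=O_q(n^{-1/2})
\]
for every~$j$, because by Stirling's formula the numerator is $O_q(1/n)$ and the denominator is $\Omega_q(n^{-1/2})$. Hence $\E|d_l-\theta l|=\Omega_q(\sqrt n)$. Each of these approximately $n/3$ terms of~\eqref{eq:walk} is therefore $\Omega_q(n^{-1/2})$. This proves the first assertion.

For $q=2$, consider
\[
g(n,d)=\sum_{j\ne d}\min\Bigl\{\binom nj,\binom nd\Bigr\}.
\]
We have $g(n,d)=g(n,n-d)$ and, for $d\le n/2$,
\[
g(n,d)=(n-2d)\binom nd+2\sum_{j<d}\binom nj.
\]
By Pascal's rule, $g$ satisfies~\eqref{eq:rec} with equality; for $d=n/2$ one also uses $g(n-1,d)=g(n-1,d-1)$. Since $g(0,0)=0$, induction gives $\Delta\ge g$. Thus
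\[
\delta(n,d)\ge\sum_{j=0}^n\min\Bigl\{1,\binom nj\Big/\binom nd\Bigr\}-1
\ge 2^n\Big/\binom n{\lfloor n/2\rfloor}-1\ge\sqrt{\frac{\pi n}2}-1.\qedhere
\]
\end{proof}

\begin{theorem}\label{th:col}
For every integer $q\ge2$ there is $\gamma>0$ with the following property. If $n$ is sufficiently large and $k\le\gamma\sqrt n/\log_qn$, then $H(n,q)$ has at most
\[
\exp\bigl(q^{\,n-\gamma\sqrt n}\bigr)
\]
perfect $k$-colorings, all quotient matrices taken together. For $q=2$ and fixed~$k$, the bound can be replaced by $\exp\bigl(2^{\,n-\sqrt{\pi n/2}+O_k(\log n)}\bigr)$.
\end{theorem}

\begin{proof}
Consider a perfect $k$-coloring, and let $J$ be the set of those $d$ for which $\lambda_d$ is an eigenvalue of its quotient matrix. Then $|J|\le k$. By Lemma~\ref{l:eig}, the characteristic function $f_i$ of color~$i$ is a sum $\sum_{d\in J}\phi_{i,d}$ with $\phi_{i,d}\in U(n,d)$. For $d\in J$, put
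\[
h_{i,d}=\prod_{d'\in J\setminus\{d\}}(A-\lambda_{d'}I)\,f_i
=\prod_{d'\in J\setminus\{d\}}(\lambda_d-\lambda_{d'})\cdot\phi_{i,d}.
\]
The first expression is integer-valued, so $h_{i,d}\in L(n,d)$. The second gives
\[
|h_{i,d}|^2\le(qn)^{2k-2}|f_i|^2\le(qn)^{2k-2}q^n.
\]
The set $J$ and the at most $k^2$ vectors $h_{i,d}$ determine the coloring.

The automorphisms of $H(n,q)$ preserve $L(n,d)$ and act irreducibly on its span. So Lemma~\ref{l:count} applies, with $\sigma^2=q^{\delta(n,d)}$ and $\tau\le10(n\ln q+2)$. Put $\delta=\min_d\delta(n,d)$. There are at most $2^{n+1}$ sets~$J$, so the natural logarithm of the number of colorings is at most
\[
n+1+k^2\Bigl(1+100\pi(n\ln q+2)^2(qn)^{2k-2}q^{\,n-\delta}\Bigr).
\]
Take $\gamma=\gamma_0/4$, with $\gamma_0$ from Lemma~\ref{l:det}. Then $\delta\ge4\gamma\sqrt n$, while $(qn)^{2k}\le q^{(2+o(1))\gamma\sqrt n}$. This proves the first bound. The second follows from the estimate for $q=2$ in Lemma~\ref{l:det}.
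\end{proof}

The same reasoning applies to bent functions, which are closely related to perfect colorings; see~\cite{PotBook}. Let $n$ be even. The \emph{Walsh transform} of $f:\{0,1\}^n\to\R$ is
\[
(Wf)(u)=\sum_x(-1)^{u\cdot x}f(x).
\]
A Boolean function $b$ is \emph{bent} if the Walsh transform of $(-1)^b$ takes only the values $\pm2^{n/2}$. Let $B(n)$ be the number of bent functions in $n$ variables. It is known that $\log_2B(n)$ is at least of order $n2^{n/2}$~\cite{PTT} and at most $(\frac{11}{32}+o(1))2^n$~\cite{PotBent}. The divisibility of Walsh coefficients underlies the classical bound through the algebraic degree, and it is the only property of the transform that we use.

\begin{theorem}\label{th:bent}
For even $n\to\infty$,
\[
\log_2B(n)=O\bigl(n^2\,2^{\,n-\sqrt{n/(2\pi)}}\bigr).
\]
In particular, $B(n)=2^{o(2^n)}$.
\end{theorem}

\begin{proof}
Let $L$ be the lattice of integer-valued functions $f$ on $\{0,1\}^n$ such that all values of $Wf$ are divisible by $2^{n/2}$. It has rank $2^n$. If $b$ is bent, then $(-1)^b$ is a vector of $L$ with squared norm~$2^n$.

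The maps $f(x)\mapsto f(x+a)$ and $f(x)\mapsto(-1)^{a\cdot x}f(x)$ are isometries of~$L$: the first changes signs of the values of $Wf$, and the second permutes these values. They act irreducibly. Indeed, the characters span all functions, so a nonzero invariant subspace is closed under multiplication by arbitrary functions. It therefore contains the characteristic function of a point and, by translation, of every point.

The matrix of $W$ is the $n$th tensor power of $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$, whose Smith normal form is $\operatorname{diag}(1,2)$. So unimodular row and column operations turn $W$ into a diagonal matrix in which $2^j$ occurs $\binom nj$ times. The determinant of $L$ is its index in the lattice of all integer-valued functions, and hence
\[
\log_2\det L=\sum_{j<n/2}\Bigl(\frac n2-j\Bigr)\binom nj=\frac n4\binom n{n/2}.
\]
For $\sigma=(\det L)^{1/2^n}$, Stirling's formula gives
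\[
\log_2\sigma^2=\frac n2\binom n{n/2}2^{-n}=\sqrt{\frac n{2\pi}}+o(1).
\]
It remains to apply Lemma~\ref{l:count} with $R=2^n$ and $\tau=O(n)$.
\end{proof}

Tokareva~\cite{Tok} conjectured that every Boolean function in $n$ variables of algebraic degree at most $n/2$ is the sum, modulo~$2$, of two bent functions. This fails for all large~$n$, in the following strong form.

\begin{corollary}
There is a constant $c>0$ such that, as even $n\to\infty$, almost every Boolean function of algebraic degree at most $n/2$ is not a sum of at most $c\,n^{-2}\,2^{\sqrt{n/(2\pi)}}$ bent functions.
\end{corollary}

\begin{proof}
There are at least $2^{2^{n-1}}$ functions of algebraic degree at most $n/2$. The number of sums of at most $s$ bent functions is at most $(B(n)+1)^s$. For the stated $s$ and small~$c$, this is at most $2^{2^{n-2}}$ by Theorem~\ref{th:bent}.
\end{proof}

\end{document}
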